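\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\FF{\mathbb F}
\newcommand\GG{\mathbb G}
\newcommand\DD{\mathbb D}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cK{\mathcal K}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\be{\mathbf e}
\newcommand\ot{\otimes}
\newcommand\pair[2]{\langle #1,#2\rangle}
\DeclareMathOperator\Hom{Hom}
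\DeclareMathOperator\End{End}
\DeclareMathOperator\Sol{Sol}
\DeclareMathOperator\Spa{Spa}
\DeclareMathOperator\con{con}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\im{im}
\DeclareMathOperator\pr{pr}

\title[Rank logic and invertible-map equivalences on finite groups]{Rank logic and invertible-map equivalences\\on finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no fixed level of the invertible-map test decides isomorphism of finite groups, even for $p$-groups of class two and with linear algebra over all prime fields available. It follows that rank logic does not capture polynomial time on finite groups, and neither does any other extension of fixed-point logic by linear-algebraic operators over finite fields. We also obtain that no fixed level of the test decides isomorphism of strongly regular graphs. Our main technique is a construction of compatible $\FF_p$-valued measures on the local solutions of an unsolvable linear system over $\ZZ/p^N$, by descent on perfectoid spaces and the Fargues--Fontaine curve.
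\end{abstract}

\maketitle

\section{Introduction}

A \emph{refinement test} for isomorphism colours the $k$-tuples of a finite structure by their isomorphism types and refines this colouring until it is stable. For fixed $k$, this takes polynomial time, and structures with different stable colourings are non-isomorphic. The classical example is the Weisfeiler--Leman test, which refines by counting and bounds the power of fixed-point logic with counting. By a theorem of Cai, F\"urer and Immerman \cite{CFI}, no fixed level of it decides isomorphism of graphs.

The examples in \cite{CFI} encode linear equations over $\FF_2$. This has led to \emph{rank logic} \cite{DGHL,GP} and to the \emph{invertible-map test} of Dawar and Holm \cite{DH}, which refines by simultaneous similarity of matrices over finite fields. This test bounds the power of all extensions of fixed-point logic by linear-algebraic operators over such fields \cite{DGP}. Its incompleteness on graphs was proved by Dawar, Gr\"adel and Lichter \cite{DGL}, who combined \cite{DGP} with Lichter's separation of rank logic from polynomial time \cite{Lichter}.

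For finite groups, the corresponding questions have been harder to approach. Brachter and Schweitzer \cite{BrS} asked whether a fixed level of the Weisfeiler--Leman test identifies all finite groups, and a negative answer was obtained only very recently \cite{WLgroups,WLsrg}. On the other hand, Qiao and Zhang \cite{QZ} have announced a polynomial-time isomorphism test for groups given by their multiplication tables. The groups in \cite{WLgroups,WLsrg} are told apart by a trace, that is, by linear algebra. It is therefore natural to ask whether a fixed level of the invertible-map test identifies all finite groups, and whether rank logic captures polynomial time on them. To our knowledge, both questions were open.

In this paper, we answer both in the negative.

\medskip

More concretely, write $G\equiv_k G'$ if Duplicator wins the invertible-map game with $k$ pebbles on $G$ and $G'$, where Spoiler may choose a new prime in every round (Definition~\ref{d:game}).

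\begin{introtheorem}[Theorem~\ref{t:main}]\label{t:intro-main}
Let $p$ be an odd prime and $k\ge2$. There are non-isomorphic finite $p$-groups $G$, $G'$ of class two, generated by $O(k^3)$ elements, with $G\equiv_k G'$.
\end{introtheorem}

This has the following consequences.

\begin{introtheorem}[Corollary~\ref{c:logic}, Corollary~\ref{c:srg}]\label{t:intro-appl}
\leavevmode
\begin{enumerate}
\item[(a)] There is a polynomial-time decidable, isomorphism-closed class of finite groups which is not definable in rank logic, nor in the linear-algebraic logic of \cite{DGP} over all primes.
\item[(b)] For every $k\ge2$, there are non-isomorphic strongly regular graphs which are $\equiv_k$-equivalent.
\end{enumerate}
\end{introtheorem}

Our groups are two extensions of $Q=(\ZZ/p^N)^d$ by the same module. Identifying the two extensions amounts to solving a linear system $\delta\psi=\omega$, where $\omega$ is a matrix with trace $p^{N-1}$. The trace prevents a global solution, but there are solutions over every proper summand $U$ of $Q$. This follows the pattern of \cite{WLgroups,WLsrg}, and it is enough to defeat linear algebra in every characteristic other than $p$.

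The difficulty lies in characteristic $p$. As in \cite{Lichter}, we work over $\ZZ/p^N$ for large $N$ and build Duplicator's matrices as signed sums of local isomorphisms.

\begin{introtheorem}[Theorem~\ref{t:measures}]\label{t:intro-measures}
Let $d>4s$ and let $N$ be sufficiently large. For all summands $U\subseteq Q$ of rank at most $s$, there are $\FF_p$-valued measures of total mass $1$ on the solutions over $U$ which are compatible under restriction.
\end{introtheorem}

For graphs, one can fix a base graph, and with it the finite set of local pieces, before enlarging the ring. In our groups, the local pieces are the summands of $(\ZZ/p^N)^d$, whose number grows with $N$. We therefore treat all summands of $\ZZ_p^d$ at once. Measures on $(\QQ_p/\ZZ_p)^r$ can be read off from functions on a perfectoid polydisc, and the required compatibilities turn into a descent problem. We solve it on an annulus of the Fargues--Fontaine curve (Proposition~\ref{p:additive}), make the solution compatible with Frobenius (Proposition~\ref{p:multiplicative}), and return to a finite level by compactness.

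This argument gives no explicit bound on $N$, so we do not obtain an explicit lower bound for $k$ in terms of the group order. We also do not know whether Theorem~\ref{t:intro-main} holds for groups of bounded exponent.

\tableofcontents

\section{Background}

We fix an odd prime $p$.

\subsection{Summands and measures}\label{ss:summands}

A \emph{summand} of a free module is a submodule spanned by part of a basis. Over $\ZZ/p^N$, the Smith normal form shows that any $r$ elements of a free module of finite rank lie in a summand of rank at most $r$. Moreover, if $U\subseteq V$ are both summands, then $U$ is a summand of $V$. We write $(-)^\vee$ for linear duals. This functor is exact on finite $\ZZ/p^N$-modules.

A \emph{measure} on an abelian group $P$ with values in a field $\FF$ is an element of the group algebra $\FF[P]$, viewed as a finitely supported function on $P$. Its \emph{mass} is the sum of its values. A homomorphism $m\colon P\to P'$ induces a pushforward $m_*\colon\FF[P]\to\FF[P']$. If $P$ is a finite $p$-group, then $\FF_p[P]$ is local, so every measure of non-zero mass in it is a unit.

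\subsection{The invertible-map game}

We regard a group as a structure with one ternary relation, the graph of its multiplication. For $P\subseteq X^m\times X^m$, let $\chi_P$ be its characteristic matrix, with rows and columns indexed by $X^m$.

\begin{definition}[\cite{DH}]\label{d:game}
The \emph{invertible-map game} with $k$ pairs of pebbles is played on finite structures $X$, $X'$ of the same size. A round consists of three steps.
\begin{enumerate}
\item Spoiler chooses a prime $\ell$ and picks up $2m\le k$ pairs of pebbles.
\item Duplicator chooses partitions of $X^m\times X^m$ and of $X'^m\times X'^m$, a bijection $P\mapsto P'$ between their blocks, and an invertible matrix $S$ over $\FF_\ell$ with $S\chi_P=\chi_{P'}S$ for all $P$.
\item Spoiler chooses a block $P$ and places the pebbles on a tuple in $P$ and a tuple in $P'$.
\end{enumerate}
Spoiler wins if at some point the pebbles do not define a partial isomorphism. We write $X\equiv_k X'$ if Duplicator can prevent this forever, starting with no pebbles placed.
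\end{definition}

\begin{theorem}[\cite{DH,DGP}]\label{t:logic}
For every sentence of the linear-algebraic logic $\mathrm{LA}^\omega$ over all primes, and in particular for every sentence of rank logic, there is a $k$ such that the sentence has the same truth value in any two $\equiv_k$-equivalent structures.
\end{theorem}

\subsection{Perfectoid spaces}

We refer to \cite{Scholze} for perfectoid spaces and the v-topology. Fibre products of affinoid perfectoid spaces are affinoid perfectoid, and a function on a perfectoid space which vanishes at all geometric points is zero. We need the following three results.

\begin{theorem}\label{t:perfectoid}
Let $T$ be an affinoid perfectoid space over $\QQ_p$.
\begin{enumerate}
\item[(a)] The structure presheaf $\cO$ is a v-sheaf, and $H^1_v(T,\cO)=0$.
\item[(b)] For every ideal $I\subseteq\cO(T)$, there is an affinoid perfectoid space $\cW\to T$ which is universal among perfectoid spaces over $T$ on which $I$ vanishes. The map $\cO(T)\to\cO(\cW)$ is surjective.
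\item[(c)] Let $V'\to V$ be a proper morphism of varieties over $\QQ_p$, and let $T\to V^{\mathrm{an}}$ be a morphism such that every geometric point of $T$ lifts to $V'^{\mathrm{an}}$. Then the morphism lifts to $V'^{\mathrm{an}}$ on an affinoid v-cover of $T$.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem~8.7 and Proposition~8.8]{Scholze}. For (b), see \cite[Theorem~7.4 and Remark~7.5]{BhS}. Part (c) is \cite[Lemma~12.11]{Scholze}, applied to the quasicompact morphism of v-sheaves $T\times_VV'\to T$.

\subsection{The Fargues--Fontaine curve}\label{ss:FF}

Let $F$ be the completed perfection of $\overline\FF_p((\varpi))$. For an affinoid perfectoid space $T$ over $F$, the multiplicative group
\[
\GG(T):=1+\cO(T)^{\circ\circ}
\]
is a $\QQ_p$-vector space, and $\Gamma(T):=1+\varpi\,\cO^+(T)$ is a $\ZZ_p$-submodule of it.

Let $Y_T$ be the open subset of $\Spa W(\cO^+(T))$ where $p[\varpi]\neq0$. Let $B(T)$ and $B_1(T)$ be the rings of functions on its affinoid subsets
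\[
\{|p|^p\le|[\varpi]|\le|p|\}\qquad\text{and}\qquad\{|[\varpi]|=|p|\}.
\]
Restriction and Frobenius give two maps of Banach $\QQ_p$-algebras $\iota,\sigma\colon B(T)\to B_1(T)$, natural in $T$. Let $E$ be the completion of $\QQ_p(p^{1/p^\infty})$. Put $\tilde B(T):=B(T)\widehat\ot E$ and $\tilde B_1(T):=B_1(T)\widehat\ot E$, and extend $\iota$ and $\sigma$ by $E$-linearity.

\begin{theorem}\label{t:FF}
Let $T$ be an affinoid perfectoid space over $F$.
\begin{enumerate}
\item[(a)] The spaces $\Spa\tilde B(T)$ and $\Spa\tilde B_1(T)$ are affinoid perfectoid. Every geometric point of $\Spa\tilde B(T)$ factors through $\Spa\tilde B(t)$ for a geometric point $t\to T$.
\item[(b)] There is an exact sequence of $\QQ_p$-vector spaces, natural in $T$,
\[
0\longrightarrow\GG(T)\longrightarrow B(T)\xrightarrow{\ \sigma-p\iota\ }B_1(T)\longrightarrow0.
\]
\end{enumerate}
\end{theorem}

Part (a) follows from \cite[Propositions~II.1.1 and~II.1.2]{FS}. In (b), the kernel and cokernel of $\sigma-p\iota$ are $H^0$ and $H^1$ of the line bundle $\cO(1)$ on the relative Fargues--Fontaine curve. They are computed in \cite[Propositions~II.2.2 and~II.2.5(iii)]{FS}.

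We regard $\GG(T)$ as a subspace of $B(T)$ and write it additively when we do so. We also fix a continuous linear retraction $E\to\QQ_p$. It induces retractions $\pr\colon\tilde B(T)\to B(T)$ and $\pr\colon\tilde B_1(T)\to B_1(T)$, which are natural in $T$ and commute with $\iota$ and $\sigma$.

\section{Locally split extensions}

\subsection{The linear system}

Let $d\ge4$ and $n:=\binom d2$. For a commutative ring $R$, put $Q:=R^d$, with basis $e_1,\dots,e_d$, and $C:=\Lambda^2Q$. We identify $C^\vee$ with $\Lambda^2Q^\vee$. The contraction
\[
\con\colon\Hom(Q,C)=Q^\vee\ot C\longrightarrow Q,\qquad
\pair{\nu}{\con(\lambda\ot c)}=\pair{\lambda\wedge\nu}{c},
\]
is surjective and defined over $\ZZ$. Hence $A:=\ker(\con)$ is free and compatible with base change. For a summand $U\subseteq Q$, define
\[
\delta_U\colon\Hom(U,A)\longrightarrow\Hom(\Lambda^2U,C),\qquad
(\delta_U\psi)(q\wedge q'):=\psi(q')(q)-\psi(q)(q').
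\]
We abbreviate $\delta:=\delta_Q$.

\begin{definition}
For $\omega\in\End(C)$, the set of \emph{solutions over $U$} is
\[
\Sol_\omega(U):=\{\psi\in\Hom(U,A)\mid\delta_U\psi=\omega|_{\Lambda^2U}\}.
\]
\end{definition}

Let $M:=C\ot C^\vee$ be the dual of $\End(C)$. We view its elements as $n\times n$ matrices. The identity matrix $\Theta\in M$ is the trace functional. The transpose of $\delta$ is a map
\[
\partial\colon M\longrightarrow Q\ot A^\vee.
\]
It sends $M(U):=\Lambda^2U\ot C^\vee$ to $U\ot A^\vee$, and this restriction is the transpose of $\delta_U$.

\begin{lemma}\label{l:preimage}
For every summand $U$ of rank less than $d$, we have
\[
\partial^{-1}(U\ot A^\vee)=M(U)\oplus R\Theta.
\]
In particular, $\ker\partial=R\Theta$.
\end{lemma}

\begin{proof}
View $w\in M$ as an alternating map $Q^\vee\times Q^\vee\to\Lambda^2Q^\vee$, so that $\Theta(\lambda,\mu)=\lambda\wedge\mu$. For $\mu\in Q^\vee$, the map $w(-,\mu)$ is a functional on $Q^\vee\ot C$. By the definition of $\delta$,
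\[
\pair{\partial w}{\mu\ot a}=\pair{w(-,\mu)}{a}\qquad\text{for all }a\in A.
\]
So $\partial w\in U\ot A^\vee$ if and only if $w(-,\mu)$ factors through $\con$ for every $\mu\in U^\perp$. This means that for every such $\mu$, there is $\nu_\mu\in Q^\vee$ with
\[
w(\lambda,\mu)=\lambda\wedge\nu_\mu\qquad\text{for all }\lambda.
\]
The condition holds for $\Theta$ and for all elements of $M(U)$.

Conversely, assume that it holds for $w$, and choose a basis of $Q^\vee$ containing a basis of $U^\perp$. For a basis vector $\mu\in U^\perp$, we have $\mu\wedge\nu_\mu=w(\mu,\mu)=0$, so $\nu_\mu=\alpha_\mu\mu$ for a scalar $\alpha_\mu$. For two such basis vectors, $w(\mu',\mu)=-w(\mu,\mu')$ gives $\alpha_\mu=\alpha_{\mu'}$. Call the common value $\alpha$. Then $w-\alpha\Theta$ vanishes whenever one argument lies in $U^\perp$, so it belongs to $M(U)$. The sum is direct because $U^\perp$ has positive rank.
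\end{proof}

\begin{corollary}\label{c:solutions}
Let $R=\ZZ/p^N$ and $\omega\in\End(C)$, and let $U$ be a summand of rank less than~$d$.
\begin{enumerate}
\item[(a)] The set $\Sol_\omega(U)$ is non-empty.
\item[(b)] The restriction map $\ker\delta\to\ker\delta_U$ is surjective.
\item[(c)] If $\tr\omega\ne0$, then $\Sol_\omega(Q)$ is empty.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{l:preimage}, $\partial$ is injective on $M(U)$. Thus $\delta_U$ is surjective, which gives (a). The transpose of the map in (b) is
\[
(U\ot A^\vee)/\partial M(U)\longrightarrow(Q\ot A^\vee)/\im\partial,
\]
and this is injective by the same lemma. For (c), note that $\tr(\del\psi)=\pair{\partial\Theta}{\psi}=0$ for all $\psi$.
\end{proof}

\subsection{The groups}

In this subsection, $R=\ZZ/p^N$.

\begin{construction}
For $\omega\in\End(C)$, define an alternating map on $Q\oplus A$ with values in $C$ by
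\[
b_\omega\big((q,a),(q',a')\big):=a'(q)-a(q')-\omega(q\wedge q').
\]
Let $G_\omega$ be the set $(Q\oplus A)\times C$ with the multiplication
\[
(v,c)(v',c'):=\big(v+v',\,c+c'+\tfrac12b_\omega(v,v')\big).
\]
This is a finite $p$-group of class two whose commutator map is $b_\omega$.
\end{construction}

For a summand $U$, the set $U\times A\times C$ is a subgroup of every $G_\omega$. The group $\Hom(U,A)$ acts on this set by
\[
\Phi_\psi(q,a,c):=(q,a+\psi(q),c).
\]
By the definition of $\delta_U$, the map $\Phi_\psi$ is an isomorphism from this subgroup of $G_0$ to the corresponding subgroup of $G_\omega$ if and only if $\psi\in\Sol_\omega(U)$.

\begin{definition}\label{d:class}
For a finite group $G$ of class at most two and $j\ge0$, let $X_j(G)$ be the set of $g\in G$ for which the abelian group $[g,G]$ can be generated by $j$ elements. Let $\cK$ be the class of those $G$ for which there are $j\ge0$ and an abelian subgroup $H$ such that $X_j(G)$ is an abelian subgroup and $G=H\,X_j(G)$.
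\end{definition}

\begin{proposition}\label{p:non-iso}
We have $G_0\in\cK$. If $\tr\omega\ne0$, then $G_\omega\notin\cK$, and hence $G_0\not\cong G_\omega$.
\end{proposition}

\begin{proof}
Evaluation at $e_1$ maps $A$ onto $C$. Indeed, for distinct $i,j>1$, the elements
\[
e_1^\vee\ot(e_i\wedge e_j)\qquad\text{and}\qquad
e_1^\vee\ot(e_1\wedge e_j)-e_i^\vee\ot(e_i\wedge e_j)
\]
lie in $A$. As $A$ does not depend on the basis, the same holds for any basis vector in place of $e_1$.

Let $\omega$ be arbitrary and $g=(q,a,c)\in G_\omega$. If $q\ne0$, then $q$ is $p^i$ times a basis vector for some $i<N$. So $p^iC\subseteq[g,G_\omega]\subseteq C$, and $[g,G_\omega]$ needs exactly $n>d$ generators. If $q=0$, then $[g,G_\omega]=a(Q)$ needs at most $d$ generators. Thus $X_j(G_\omega)$ is the whole non-abelian group for $j\ge n$. For $j<n$, it is contained in the abelian subgroup $0\times A\times C$, with equality for $j=d$.

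Taking $j=d$ and $H=Q\times0\times0$ shows that $G_0\in\cK$. If $G_\omega\in\cK$, then $G_\omega$ contains pairwise commuting elements $(e_i,a_i,c_i)$ for $1\le i\le d$. The map $e_i\mapsto a_i$ then lies in $\Sol_\omega(Q)$, so $\tr\omega=0$ by Corollary~\ref{c:solutions}(c).
\end{proof}

\section{Measures on local solutions}

Fix $s\ge1$ and $d>4s$. Let $\epsilon\in\End(\Lambda^2\ZZ^d)$ be a matrix with trace $1$. The main result of this section is the following.

\begin{theorem}\label{t:measures}
Let $N$ be sufficiently large in terms of $p$, $d$ and $s$, let $R=\ZZ/p^N$, and put $\omega:=p^{N-1}\epsilon$. Then there are measures $\xi_U\in\FF_p[\Hom(U,A)]$, indexed by the summands $U\subseteq Q$ of rank at most $s$, such that
\begin{enumerate}
\item[(a)] $\xi_U$ has mass $1$ and is supported on $\Sol_\omega(U)$,
\item[(b)] for $U'\subseteq U$, the pushforward of $\xi_U$ under restriction is $\xi_{U'}$.
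\end{enumerate}
\end{theorem}

Until the end of its proof, the modules $Q$, $A$, $C$, $M$ are taken over $\ZZ_p$, and $\omega_\infty:=p^{-1}\epsilon$. By Lemma~\ref{l:preimage}, the map $\partial$ has the same rank over $\QQ_p$ and over $\FF_p$. Its cokernel $D$ is therefore free. Write $\pi\colon Q\ot A^\vee\to D$ for the projection.

\subsection{Descent in characteristic zero}

In this subsection, all spaces are affinoid perfectoid spaces over $\QQ_p$. The \emph{rank} of an element of $Q\ot A^\vee$ over a field is its rank as a matrix. It is at most $s$ if and only if the element lies in $U\ot A^\vee$ for an $s$-dimensional subspace $U$.

Let $Z$ be the image under $\pi$ of the variety of tensors of rank at most $s$ over $\QQ_p$. This is a cone in the affine space $D_{\QQ_p}$. For a space $T$, let $Z(T)$ be the set of $z\in D\ot\cO(T)$ which lie in $Z$ at every geometric point.

\begin{definition}
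A \emph{small lift} of $z\in Z(T)$ is an element $x\in Q\ot A^\vee\ot\cO(T)$ with $\pi(x)=z$ which has rank at most $s$ at every geometric point.
\end{definition}

\begin{lemma}\label{l:lifts}
The cone $Z$ is Zariski closed, and every $z\in Z(T)$ has a small lift on a v-cover of $T$.
\end{lemma}

\begin{proof}
Let $\cU$ be the tautological bundle on the Grassmannian $\mathrm{Gr}(s,d)$. By Lemma~\ref{l:preimage}, the kernel of $\pi\colon\cU\ot A^\vee\to D\ot\cO$ at a point $U$ is $\partial M(U)\cong M(U)$. Its dimension does not depend on $U$, so the image of this map is a subbundle $\cV$.

The total space of $\cV$ is closed in $\mathrm{Gr}(s,d)\times D_{\QQ_p}$, hence proper over $D_{\QQ_p}$. Its image is $Z$, which is therefore closed. By Theorem~\ref{t:perfectoid}(c), the element $z$ lifts to $\cV$ on a v-cover of $T$. After refining the cover, it lifts along the surjection of vector bundles $\cU\ot A^\vee\to\cV$.
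\end{proof}

Put $\rho:=\binom{2s}2$. As $d>4s$, we have $3\rho<n$.

\begin{lemma}\label{l:cocycle}
Let $x,x'$ be small lifts of $z\in Z(T)$. There is a unique $w(x,x')\in M\ot\cO(T)$ which has rank at most $\rho$ at every geometric point and satisfies $\partial w(x,x')=x-x'$. It is natural in $T$, and for any third small lift $x''$,
\[
w(x,x')+w(x',x'')=w(x,x''),\qquad w(px,px')=p\,w(x,x').
\]
\end{lemma}

\begin{proof}
Choose $w\in M\ot\cO(T)$ with $\partial w=x-x'$. At a geometric point, $x-x'$ lies in $U\ot A^\vee$ for a subspace $U$ of dimension $2s$. By Lemma~\ref{l:preimage}, there is a scalar $\alpha$ with $w-\alpha\Theta\in M(U)$, so $w-\alpha\Theta$ has rank at most $\rho$. Since $2\rho<n$, there is only one scalar with the latter property.

We claim that these scalars form a function on $T$. The variety of pairs $(w,\alpha)$ such that $w-\alpha\Theta$ has rank at most $\rho$ is finite over $M_{\QQ_p}$, because $\alpha$ is an eigenvalue of $w$. By Theorem~\ref{t:perfectoid}(c), the scalars form a function $\alpha$ on a v-cover $T'\to T$. Its two pullbacks to $T'\times_TT'$ agree at all geometric points, so $\alpha\in\cO(T)$ by Theorem~\ref{t:perfectoid}(a). Set $w(x,x'):=w-\alpha\Theta$.

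Finally, $\ker\partial$ consists of the scalar matrices, and a non-zero scalar matrix is not a sum of three matrices of rank at most $\rho$. This implies uniqueness, naturality, and the two identities.
\end{proof}

We put $c(x,x'):=\pair{w(x,x')}{\omega_\infty}\in\cO(T)$.

\begin{proposition}\label{p:additive}
Let $\cW$ be a space and $z\in Z(\cW)$. To every $T\to\cW$ and every small lift $x$ of $z|_T$, one can assign an element $f(x)\in\cO(T)$, naturally in $T$, such that
\[
f(x)-f(x')=c(x,x').
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{l:lifts}, there is a small lift $x_0$ on a v-cover $\cW'\to\cW$. Let $p_1,p_2$ be the projections from $\cW'\times_\cW\cW'$. By Lemma~\ref{l:cocycle}, the function $c(p_1^*x_0,p_2^*x_0)$ is a \v Cech $1$-cocycle. As $H^1_v(\cW,\cO)=0$, it equals $p_1^*f_0-p_2^*f_0$ for some $f_0\in\cO(\cW')$.

Given $T$ and $x$, consider the function $f_0+c(x,x_0)$ on $T\times_\cW\cW'$. Its two pullbacks to $T\times_\cW\cW'\times_\cW\cW'$ agree by the cocycle identity, so it descends to a function $f(x)$ on $T$. The asserted properties can be checked on the cover, where they follow from Lemma~\ref{l:cocycle}.
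\end{proof}

\subsection{Compatibility with Frobenius}

From now on, $T$ denotes an affinoid perfectoid space over the field $F$ from Section~\ref{ss:FF}.

\begin{definition}
An element $x\in Q\ot A^\vee\ot\Gamma(T)$ is \emph{admissible} if at every geometric point $t\to T$, it is of the form $\sum_{i=1}^su_i\ot b_i$ with $u_i\in Q$ and $b_i\in A^\vee\ot\Gamma(t)$.
\end{definition}

\begin{proposition}\label{p:multiplicative}
To every $T$ and every admissible $x$, one can assign an element $g(x)\in\GG(T)$, naturally in $T$, such that $g(0)=0$ and
\begin{equation}\label{e:equivariance}
g(x+\partial w)=g(x)+\pair{w}{\omega_\infty}
\end{equation}
whenever $x$ and $x+\partial w$ are admissible and $w=v\ot\gamma$ with $v\in C$ and $\gamma\in C^\vee\ot\Gamma(T)$.
\end{proposition}

\begin{proof}
The functor $T\mapsto D\ot\Gamma(T)$ is represented by a closed perfectoid polydisc $S$ over $F$. Let $z\in D\ot\Gamma(S)\subseteq D\ot B(S)$ be the universal element. Then $\sigma z=p\,\iota z$. Applying Theorem~\ref{t:perfectoid}(b) to the equations of $Z$, we obtain affinoid perfectoid spaces
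\[
\cW:=\{z\in Z\}\subseteq\Spa\tilde B(S),\qquad
\cW_1:=\{\iota z\in Z\}\subseteq\Spa\tilde B_1(S).
\]
Since $Z$ is a cone, both $\iota$ and $\sigma$ induce morphisms $\cW_1\to\cW$.

Choose $f$ for $(\cW,z)$ as in Proposition~\ref{p:additive}. A space over $\cW_1$ is a space over $\cW$ in two ways, and we write $f_\iota$ and $f_\sigma$ for the resulting assignments. If $x$ is a small lift of $\iota z$ on such a space, then $px$ is a small lift of $\sigma z$. The function
\[
f_\sigma(px)-p\,f_\iota(x)
\]
does not depend on $x$, because $c(px,px')=p\,c(x,x')$. Small lifts exist v-locally, so this function is the pullback of a single function on $\cW_1$. By Theorem~\ref{t:perfectoid}(b), the latter is the restriction of some $\beta\in\tilde B_1(S)$. By Theorem~\ref{t:FF}(b), there is $h\in B(S)$ with
\[
(\sigma-p\iota)h=\pr(\beta).
\]

Now let $x$ be an admissible element over $T$. The element $\pi(x)$ defines a morphism $T\to S$. By Theorem~\ref{t:FF}(a), the tensor $x$ has rank at most $s$ at every geometric point of $\Spa\tilde B(T)$. Hence $\Spa\tilde B(T)$ maps to $\cW$, the space $\Spa\tilde B_1(T)$ maps to $\cW_1$, and $x$ is a small lift of the pullback of $z$. We obtain $f(x)\in\tilde B(T)$. As $f$ is natural and $\sigma x=p\,\iota x$,
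\[
(\sigma-p\iota)f(x)=f_\sigma(p\,\iota x)-p\,f_\iota(\iota x)=\beta|_T.
\]
Thus $g(x):=\pr(f(x))-h|_T$ is annihilated by $\sigma-p\iota$. It lies in $\GG(T)$ by Theorem~\ref{t:FF}(b), and it is natural in $T$.

In the situation of \eqref{e:equivariance}, the elements $x$ and $x+\partial w$ define the same morphism $T\to S$. The matrix $w$ has rank at most $1\le\rho$, so
\[
f(x+\partial w)-f(x)=\pair w{\omega_\infty}.
\]
The right-hand side lies in $B(T)$ and is fixed by $\pr$, which proves \eqref{e:equivariance}. Subtracting the constant $g(0)\in\GG(\Spa F)$ gives the normalization.
\end{proof}

\subsection{From functions to measures}

We now write $\GG(T)\subseteq\cO(T)$ multiplicatively.

Let $P$ be a free $\ZZ_p$-module with basis $v_1,\dots,v_l$. The functor $T\mapsto P^\vee\ot\Gamma(T)=\Hom(P,\Gamma(T))$ is represented by the closed perfectoid polydisc $\DD_P$ with ring of functions
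\[
\cA_P=F\big\langle(y_1/\varpi)^{1/p^\infty},\dots,(y_l/\varpi)^{1/p^\infty}\big\rangle.
\]
The universal element extends to a continuous linear map
\[
P\ot\QQ_p\longrightarrow\GG(\DD_P),\qquad a\longmapsto\be^a,
\]
with $\be^{v_i}=1+y_i$. A linear map $m\colon P\to P'$ induces $\DD_{P'}\to\DD_P$, and hence a continuous homomorphism $m_*\colon\cA_P\to\cA_{P'}$ with $m_*\be^a=\be^{m(a)}$.

Put $\bar P:=P\ot\QQ_p/\ZZ_p$. Let $c_0(\bar P)$ be the completion of the group algebra $F[\bar P]$ with respect to the supremum norm. Pushforwards extend to these completions.

\begin{lemma}\label{l:tau}
There is a continuous $F$-algebra homomorphism $\tau\colon\cA_P\to c_0(\bar P)$ with $\tau(\be^a)=[a+P]$ for all $a\in P\ot\QQ_p$. It commutes with all maps $m_*$.
\end{lemma}

\begin{proof}
Define $\tau$ on $F[y_1^{1/p^\infty},\dots,y_l^{1/p^\infty}]$ by $y_i^{1/p^j}\mapsto[p^{-j}v_i+P]-1$. Then $\tau(y_i)=0$, so a monomial is sent to zero unless all its exponents are less than $1$. Each remaining monomial has norm at least $|\varpi|^l$. Its image has coefficients in $\FF_p$, and hence norm at most $1$. As the monomials form an orthogonal basis of $\cA_P$, the map $\tau$ is bounded and extends to $\cA_P$.

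The formula for $\tau(\be^a)$ holds if the coordinates of $a$ lie in $\ZZ[1/p]_{\ge0}$, and thus for all $a$ by continuity. The elements $\be^a$ span a dense subspace, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:measures}]
Let $0\le r\le s$, and let $(b_1,\dots,b_r)$ be the universal element on $\DD_{A^r}$, where $b_i\in A^\vee\ot\Gamma(\DD_{A^r})$. For $u=(u_1,\dots,u_r)\in Q^r$, put
\[
x_u:=\sum_{i=1}^ru_i\ot b_i,\qquad
g_u:=g(x_u)\in\cA_{A^r},\qquad
\mu_u:=\tau(g_u)\in c_0(\bar A^r).
\]
We establish three properties of the elements $\mu_u$.

\emph{Compatibility.} Let $m$ be an $r'\times r$ matrix over $\ZZ_p$ with $r'\le s$. It defines maps $Q^r\to Q^{r'}$ and $A^r\to A^{r'}$. The pullback of $x_u$ to $\DD_{A^{r'}}$ is $x_{mu}$. By naturality of $g$ and $\tau$,
\begin{equation}\label{e:compatible}
m_*\mu_u=\mu_{mu}.
\end{equation}
For $r'=0$, this says that $\mu_u$ has mass $1$.

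\emph{Support.} Fix $i\ne j$ and define $\delta_{ij}\colon A^r\to C$ by $\delta_{ij}(a):=a_j(u_i)-a_i(u_j)$. Let $(b_1,\dots,b_r,\gamma)$ be the universal element on $\DD_{A^r\oplus C}$, and put $w:=(u_i\wedge u_j)\ot\gamma$. The pullbacks of $x_u$ defined by the two maps $(1,0),(1,\delta_{ij})\colon A^r\to A^r\oplus C$ are $x_u$ and $x_u+\partial w$. In particular, both are admissible, and \eqref{e:equivariance} becomes
\[
(1,\delta_{ij})_*g_u=\big((1,0)_*g_u\big)\cdot\be^{(0,\,\omega_\infty(u_i\wedge u_j))}.
\]
Apply $\tau$. We find that $\mu_u$ has the same pushforward under $a\mapsto(a,\delta_{ij}(a))$ as under $a\mapsto(a,\omega_\infty(u_i\wedge u_j))$. Hence every $a$ in the support of $\mu_u$ satisfies
\begin{equation}\label{e:support}
a_j(u_i)-a_i(u_j)=\omega_\infty(u_i\wedge u_j)\qquad\text{in }\bar C.
\end{equation}

\emph{Continuity.} The product $T$ of the profinite set $Q^r$ with $\DD_{A^r}$ is affinoid perfectoid, and $\cO(T)$ is the ring of continuous maps $Q^r\to\cA_{A^r}$. The $x_u$ depend continuously on $u$ and define an element $x$ over $T$. Every geometric point of $T$ lies over a single $u$, so $x$ is admissible. By naturality, $g(x)$ is the map $u\mapsto g_u$. Therefore $u\mapsto\mu_u$ is continuous.

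It remains to pass to a finite level. Choose an $\FF_p$-linear map $\kappa\colon F\to\FF_p$ with $\kappa(1)=1$ which vanishes on all elements of absolute value less than $1$. Then $\xi_u:=\kappa\circ\mu_u$ has finite support, so it lies in $\FF_p[\bar A^r]$. As $\kappa$ is continuous and additive, the $\xi_u$ have mass $1$ and satisfy \eqref{e:compatible} and \eqref{e:support}. Moreover, $u\mapsto\xi_u$ is locally constant on the compact space $Q^r$. For all sufficiently large $N$, every $\xi_u$ is thus supported on $p^{-N}A^r/A^r$ and depends only on $u$ modulo $p^N$.

Fix such an $N$, identify $p^{-N}\ZZ_p/\ZZ_p$ with $R=\ZZ/p^N$ through multiplication by $p^N$, and take all modules over $R$ again. In \eqref{e:support}, this replaces $\omega_\infty$ by $\omega=p^{N-1}\epsilon$. For a summand $U$ with basis $u$, identify $\Hom(U,A)$ with $A^r$ and put $\xi_U:=\xi_u$. By \eqref{e:compatible}, this is independent of the basis and satisfies (b). By \eqref{e:support}, it satisfies (a).
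\end{proof}

\subsection{Units in every characteristic}

Fix $N$, $R$ and $\omega$ as in Theorem~\ref{t:measures}. Let $U_0$ be a summand of rank at most $s$, and let $\psi_0\in\Sol_\omega(U_0)$. For a summand $U\supseteq U_0$, put
\[
H(U):=\{\theta\in\ker\delta_U\mid\theta|_{U_0}=0\},\qquad
I(U):=\{\psi\in\Sol_\omega(U)\mid\psi|_{U_0}=\psi_0\}.
\]
If $U$ has rank less than $d$, then Corollary~\ref{c:solutions}(a) and (b) show that $I(U)$ is non-empty, hence a coset of $H(U)$, and that $H(Q)\to H(U)$ is surjective.

For primes other than $p$, the next proof uses semisimplicity of the group algebra, as does the treatment of these primes for graphs in \cite{DGP}.

\begin{proposition}\label{p:units}
For every prime $\ell$, there are a finite field $\FF$ of characteristic $\ell$ and units $\eta_U\in\FF[\Hom(U,A)]$, indexed by the summands $U\supseteq U_0$ of rank at most $s$, which are supported on $I(U)$ and compatible under restriction.
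\end{proposition}

\begin{proof}
Assume first that $\ell=p$. As $\xi_{U_0}$ has mass $1$, there is $\psi_1\in\Sol_\omega(U_0)$ with $\xi_{U_0}(\psi_1)\ne0$. By Corollary~\ref{c:solutions}(b), the difference $\psi_0-\psi_1$ extends to some $\theta\in\ker\delta$. Define
\[
\eta_U(\psi):=\begin{cases}
\xi_U(\psi-\theta|_U)&\text{if }\psi|_{U_0}=\psi_0,\\
0&\text{otherwise.}
\end{cases}
\]
These measures are compatible and supported on $I(U)$. Their mass is $\xi_{U_0}(\psi_1)\ne0$, so they are units.

Now let $\ell\ne p$, and let $\FF$ contain a primitive $p^N$-th root of unity $\zeta$. The Fourier transform
\[
\hat\eta(x):=\sum_\psi\eta(\psi)\zeta^{\pair x\psi}
\]
identifies $\FF[\Hom(U,A)]$ with the algebra of functions on $U\ot A^\vee$. It turns pushforward into restriction of functions. Let $\Sigma\subseteq Q\ot A^\vee$ be the union of the submodules $U\ot A^\vee$, for $U$ as in the statement. Call two elements of $\Sigma$ equivalent if they agree on $H(Q)$, and choose a representative of every class.

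Let $x\in\Sigma$ have representative $x_0$. There is a summand $V\supseteq U_0$ of rank at most $2s$ with $x-x_0\in V\ot A^\vee$. Put
\[
e(x):=\zeta^{\pair{x-x_0}{\psi}}\qquad\text{for }\psi\in I(V).
\]
This does not depend on $\psi$, because $H(Q)\to H(V)$ is surjective. It does not depend on $V$ either, since any two choices lie in a common summand $V'$ of rank at most $4s<d$, and $I(V')$ is non-empty. Define $\eta_U$ by $\hat\eta_U=e|_{U\ot A^\vee}$. These are compatible units.

Suppose that $x,x'\in U\ot A^\vee$ agree on $H(U)$. Then they are equivalent, and we can use the same $V\supseteq U$ for both. This gives $e(x)/e(x')=\zeta^{\pair{x-x'}\psi}$ for all $\psi\in I(U)$. By Fourier inversion, $\eta_U$ is supported on the coset $I(U)$.
\end{proof}

\section{The game on finite groups}

\begin{theorem}\label{t:main}
Let $k\ge2$, $s=3k$ and $d=12k+1$. Let $N$ and $\omega$ be as in Theorem~\ref{t:measures}. Then $G_0\not\cong G_\omega$ and $G_0\equiv_kG_\omega$. Both groups are generated by $d\binom d2$ elements.
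\end{theorem}

\begin{proof}
As $\tr\omega=p^{N-1}\ne0$, the groups are non-isomorphic by Proposition~\ref{p:non-iso}. Both have abelianization $Q\oplus A$, which is free of rank $dn$ over $\ZZ/p^N$. This gives the number of generators.

Call a position \emph{good} if there are a summand $U_0$ of rank at most $k$ and $\psi_0\in\Sol_\omega(U_0)$ such that the pebbled elements of $G_0$ lie in $U_0\times A\times C$ and are sent to their partners by $\Phi_{\psi_0}$. A good position is a partial isomorphism, and the initial position is good. We show that Duplicator can stay in good positions.

Suppose that in a good position, witnessed by $(U_0,\psi_0)$, Spoiler chooses a prime $\ell$ and picks up $2m\le k$ pairs of pebbles. For $q\in Q^m$, let $X_q$ be the set of $m$-tuples of group elements with $Q$-components $q$. It is the same set for both groups. By Section~\ref{ss:summands}, we can choose
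\begin{itemize}
\item for each $q\in Q^m$, a summand $U_q$ of rank at most $k+m$ containing $U_0$ and the entries of $q$,
\item for each pair $q,q'\in Q^m$, a summand $U_{qq'}\supseteq U_q+U_{q'}$ of rank at most $2(k+m)\le s$.
\end{itemize}

\emph{The partitions.} On both sides, Duplicator partitions each set $X_q\times X_{q'}$ into its orbits under $H(U_{qq'})$. She matches an orbit $P$ with the orbit $P':=\Phi_\psi(P)$, where $\psi\in I(U_{qq'})$. As $I(U_{qq'})$ is a coset of $H(U_{qq'})$, this is a bijection which does not depend on $\psi$.

\emph{The matrix.} Choose $\FF$ and $(\eta_U)$ as in Proposition~\ref{p:units}. For $\psi$ defined on the entries of $q$, let $\Pi_q(\psi)$ be the permutation matrix of $\Phi_\psi$ on $X_q$. Let $S$ be the block diagonal matrix with blocks
\[
S_q:=\sum_\psi\eta_{U_q}(\psi)\,\Pi_q(\psi).
\]
Each $S_q$ is the image of a unit under a representation of $\FF[\Hom(U_q,A)]$, so $S$ is invertible.

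Let $P\subseteq X_q\times X_{q'}$ be a block. For every $\psi\in I(U_{qq'})$, we have
\[
\Pi_q(\psi)\,\chi_P=\chi_{P'}\,\Pi_{q'}(\psi).
\]
Multiply by $\eta_{U_{qq'}}(\psi)$ and sum over $\psi$. The measure $\eta_{U_{qq'}}$ is supported on $I(U_{qq'})$ and has pushforwards $\eta_{U_q}$ and $\eta_{U_{q'}}$. We obtain $S_q\chi_P=\chi_{P'}S_{q'}$, that is, $S\chi_P=\chi_{P'}S$. So the families $(\chi_P)$ and $(\chi_{P'})$ are simultaneously similar over $\FF$. By the Noether--Deuring theorem, they are simultaneously similar over $\FF_\ell$. Hence Duplicator has a legal move.

\emph{The next position.} Suppose that Spoiler chooses a tuple in $P\subseteq X_q\times X_{q'}$ and a tuple in $P'$. Then some $\psi\in I(U_{qq'})$ sends the first tuple to the second. As $\psi$ extends $\psi_0$, the map $\Phi_\psi$ respects all pebbles. The $Q$-components of the pebbled elements lie in a summand of $U_{qq'}$ of rank at most $k$. Restricting $\psi$ to it shows that the new position is good.
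\end{proof}

\section{Applications}

\subsection{Linear-algebraic logics}

\begin{corollary}\label{c:logic}
The class $\cK$ from Definition~\ref{d:class} is decidable in polynomial time from the multiplication table. No sentence of $\mathrm{LA}^\omega$, and in particular no sentence of rank logic, defines it among finite groups.
\end{corollary}

\begin{proof}
The second assertion follows from Theorem~\ref{t:logic}, Proposition~\ref{p:non-iso} and Theorem~\ref{t:main}.

For the first, check that $G$ has class at most two. For each $j\le\log_2|G|$, compute $X:=X_j(G)$ and check whether it is an abelian subgroup. If so, let $g_1,\dots,g_t$ be the elements of $G$. An abelian subgroup $H$ with $G=HX$ exists if and only if there are $x_i\in X$ such that the elements $g_ix_i$ commute pairwise. This means that
\[
[g_i,g_{i'}]\,[g_i,x_{i'}]\,[x_i,g_{i'}]=1\qquad\text{for all }i,i'.
\]
As the commutator is bilinear, this is a system of linear equations over finite abelian groups, which can be solved in polynomial time.
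\end{proof}

\subsection{Strongly regular graphs}

The \emph{Latin square graph} of a finite group $G$ has vertex set $G^2$. Distinct vertices $(g,h)$ and $(g',h')$ are adjacent if $g=g'$, $h=h'$, or $gh=g'h'$. This graph is strongly regular. It is used in \cite{WLsrg} to transfer Weisfeiler--Leman lower bounds from groups to graphs, and the same transfer works here.

\begin{corollary}\label{c:srg}
For every $k\ge2$, there are non-isomorphic strongly regular graphs which are $\equiv_k$-equivalent.
\end{corollary}

\begin{proof}
Take the Latin square graphs of the groups from Theorem~\ref{t:main} for $2k$ pebbles. Duplicator treats a pebble on a vertex as two pebbles on group elements and follows her strategy on the groups. A good position extends to an isomorphism of subgroups, so it preserves equality and adjacency of vertices.

For a group $G$ of order greater than $4$, the cliques of size $|G|$ in its Latin square graph are the rows, the columns and the symbol classes. The graph therefore determines the multiplication table up to isotopy and a permutation of these three roles. Any such permutation turns a group table into an isotopic one, and isotopic groups are isomorphic \cite{Albert}. Hence the two graphs are non-isomorphic.
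\end{proof}

\end{document}
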